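\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\zz}{\mathsf z}
\newcommand{\pp}{\mathfrak p}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Radiative instability of the vortex core]{Capillary--gravity water waves with compactly supported vorticity:\\ radiative instability of the vortex core}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Small solitary capillary--gravity waves carrying a point vortex are known to be conditionally orbitally stable. We prove that a vortex core of finite size can destroy stability, because its Kelvin modes grow by radiating surface waves. We construct a two-parameter family of slow deep-water waves carrying a vortex patch. On every connected analytic family of patch waves that passes through a generic slow wave, almost every wave has infinitely many unstable eigenvalues. Neither the amplitude nor the patch has to be small. Along the regular part of the point-vortex curve of Du and Zou \cite{DZ2}, folds included, we show that the regularized waves are generically unstable, both for patches and for a uniformly dense class of smooth monotone cores. We also compute the growth rate in a deep-vortex limit, and prove that every spectrally unstable patch wave is nonlinearly orbitally unstable. The main step is an analytic continuation of the surface response across the continuous spectrum, valid at arbitrary amplitude.
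\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A solitary wave on deep water can carry a submerged vortex. The stability theory for such waves treats the vortex as a point. A point vortex is a model for a core of finite size, and this paper asks whether the waves are stable when the model is replaced by a solution of the Euler equations. For vortex patches, and for a dense class of smooth cores, we show that they generically are not.

We fix the gravity $g>0$, the surface tension $\sigma>0$ and the circulation $\Gamma>0$. In a frame with velocity $-We_1$, the relative velocity $v$ and the pressure $\mathsf p$ satisfy
\begin{equation}\label{euler}
\begin{aligned}
&v_t+(v\cdot\nabla)v+\nabla\mathsf p+ge_2=0,\qquad\nabla\cdot v=0&&\text{in }\{p_2<\eta(t,p_1)\},\\
&\eta_t=v\cdot(-\eta',1),\qquad\mathsf p=\sigma\kappa&&\text{on }\{p_2=\eta(t,p_1)\},
\end{aligned}
\end{equation}
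where $\kappa=-\eta''(1+\eta'^2)^{-3/2}$. At infinity, $\eta\to0$ and $v\to We_1$. The vorticity $\omega$ has compact support and integral $\Gamma$, and $0<W<c_{\min}:=(4g\sigma)^{1/4}$.

Shatah, Walsh and Zeng \cite{SWZ} constructed small steady solutions with a point vortex or a finite core; see also \cite{CWW}, and \cite{CVWW} for large gravity waves in finite depth. Du and Zou constructed a branch of slow point-vortex waves with fixed circulation \cite{DZ1}. They continued it to a global curve and regularized compact arcs of that curve by smooth cores \cite{DZ2}.

Much less is known about stability. Varholm, Wahl\'en and Walsh \cite{VWW} proved that small waves with one point vortex are conditionally orbitally stable, and Le \cite{Le} proved instability for a pair of point vortices. Slease, Walsh and Zhong \cite{SlWZ} proved conditional stability for one point vortex in finite depth, and observed that even linear stability is largely unknown beyond these cases. For finite cores, Du and Zou announce conditional orbital tracking over a logarithmic time, and they point out that their Hessian analysis leaves out the internal motions of the core \cite[Sections~1 and~6]{DZ2}. We know of no earlier result that decides the stability of one of these finite-core waves. Without a free surface, circular patches and energy-maximizing vortex pairs are stable \cite{WP,BNL}.

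The instability found here needs both the core and the surface. The Kelvin waves on the boundary of a patch have negative energy. Their frequencies lie in the continuous spectrum of the surface waves, which have positive energy. A Kelvin wave that radiates therefore grows. This mechanism was discovered for sound by Broadbent and Moore \cite{BM}, and it is familiar for shallow-water and stratified vortices \cite{Ford,LB}. For Schr\"odinger equations, the corresponding statement about embedded eigenvalues of negative energy is due to Grillakis \cite{Gr} and to Cuccagna, Pelinovsky and Vougalter \cite{CPV}.

Two difficulties prevent a direct application of these ideas. First, at finite amplitude there is no small parameter. Second, a core of radius $\eps$ oscillates at a frequency of order $\eps^{-2}$, and it resonates with capillary waves far too short to reach its depth. One expects a growth rate that is exponentially small in $\eps$, so an expansion in powers of $\eps$ is of no use.

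We avoid computing this rate. We prove that, at any amplitude, each sufficiently fast Kelvin mode has a complex frequency that depends analytically on the wave and whose imaginary part is nonnegative. It is then enough to find one wave for which the imaginary part is positive. We find it among deep vortices whose resonant wavelength is comparable to their depth. The analytic continuation uses the complex deformations of Aguilar and Combes \cite{AC} and Hunziker \cite{Hun}. We deform by dilating arclength, which makes the deformed operator elliptic uniformly at high frequency, however large the wave is.

\subsection{Main results}

We describe steady waves in the conformal variables of \cite{DZ2}. Let $Y\in H^8_{\rm e}(\R)$ be real and even, with $\inf(1+|D|Y)>0$. Then
\[
Z(z):=z+\frac1\pi\int_\R\frac{Y(x)}{z-x}\,dx
\]
maps the lower half-plane $\Pi_-$ conformally onto the region under a graph, and $\Im Z=Y$ on $\R$. We write $\ell:=|Z'|$ on $\R$ and $\kappa(Y)$ for the curvature. The relative stream function is
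\[
\Psi(z)=W\Im z+\frac1{2\pi}\int_{\Pi_-}\log\frac{|z-\overline{z'}|}{|z-z'|}\,\omega(Z(z'))\,|Z'(z')|^2\,dA(z').
\]
A \emph{wave} is a symmetric configuration with $0<W<c_{\min}$ in which $\omega$ is constant along streamlines and
\begin{equation}\label{bern}
gY+\sigma\kappa(Y)+\frac{q^2}{2\ell^2}-\frac{W^2}2=0,\qquad q:=\partial_y\Psi|_{y=0}.
\end{equation}
We call $\tau$ an \emph{unstable frequency} if $\Im\tau>0$ and the linearization of \eqref{euler} at the wave has a nonzero finite-energy solution proportional to $e^{-\ii\tau t}$. The wave is then \emph{spectrally unstable}. Our perturbations only rearrange the vorticity, and they need not be symmetric.

\smallskip\noindent\textit{Waves carrying a vortex patch.}
In a \emph{patch wave}, $\omega$ equals $\omega_*:=\Gamma/(\pi\eps^2)$ on a submerged domain of area $\pi\eps^2$ and vanishes elsewhere. The boundary of this domain is a $C^1$ Jordan curve without stagnation points. Let $2\pi/\Omega_*$ be the period of the particles on it, and let $\zz:\partial B_1\to\Pi_-$ be a positively oriented $C^1$ embedding that parametrizes its preimage. An \emph{analytic family} of patch waves is a connected finite-dimensional real-analytic manifold $\mathscr M$ together with an analytic map
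\[
\mathscr M\ni\pp\longmapsto(Y,\zz,W)\in H^8_{\rm e}(\R)\times C^1(\partial B_1)\times\R
\]
whose values are patch waves. Set $a_0(W):=\Gamma/(4\pi W)$.

\begin{theorem}[Generic instability of patch waves]\label{T1}
Fix $g,\sigma,\Gamma>0$. There are $W_0,\delta_0>0$ and an analytic family of patch waves
\[
\mathscr S=\{(W,\eps):0<W<W_0,\ 0<\eps<\delta_0a_0(W)\},
\]
which tends as $\eps\to0$ to the point-vortex branch of \cite{DZ1}. There is a set $\mathscr N\subset\mathscr S$ of measure zero such that {\rm(i)} and {\rm(ii)} hold for every analytic family $\mathscr M$ of patch waves containing at least one wave of $\mathscr S\setminus\mathscr N$.
\begin{enumerate}
\item[(i)] The waves of $\mathscr M$ that are not spectrally unstable lie, locally, in the zero set of a nonzero analytic function. In particular, they lie in a closed nowhere dense set of measure zero.
\item[(ii)] Almost every wave of $\mathscr M$ has infinitely many unstable frequencies. For every sufficiently large integer $n$ it has one of the form
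\[
\tau_n=n\Omega_*-\frac{\omega_*}2+O(n^{-1}).
\]
\item[(iii)] For the waves of $\mathscr S$, put $k:=\omega_*^2/(4g)$. If $W\to0$ and $ka_0(W)$ tends to a limit in $(1,\infty)$, then there is an unstable frequency with
\begin{equation}\label{rate}
\Re\tau\sim\frac{\omega_*}2,\qquad\Im\tau\sim\frac{\pi\omega_*}2\,(k\eps)^4e^{-2ka_0(W)}.
\end{equation}
\end{enumerate}
\end{theorem}

One may take $\mathscr M=\mathscr S$, or any analytic continuation of $\mathscr S$. The members of $\mathscr M$ are not assumed to be small or nondegenerate, and their patches may have any size and shape. If $\mathscr M$ is a curve, the exceptional waves in (i) are isolated.

\smallskip\noindent\textit{Regularization along the point-vortex curve.}
For a point vortex at $Z(-\ii a)$, write $Z'(-\ii a)=\alpha>0$ and $Z''(-\ii a)=\ii b$. The steady problem is $\mathscr F(Y,a,W)=0$, where $\mathscr F=(B,P)$ takes values in $H^6_{\rm e}\times\R$. Here $B$ is the left side of \eqref{bern} with $q=W-\Gamma a/(\pi(x^2+a^2))$, and
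\begin{equation}\label{drift}
P:=W-\frac{\Gamma}{4\pi a}-\frac{\Gamma b}{4\pi\alpha}.
\end{equation}
Among the solutions at which $D\mathscr F$ is onto, let $\mathscr C_{\rm reg}$ be the connected component containing the slow branch. It is an analytic curve, and it continues through simple speed folds \cite[Lemma~2.7 and Theorem~1.2]{DZ2}.

A \emph{core} is a radial function $U$ of $X=re^{\ii\vartheta}$ satisfying
\[
-\Delta U=f(U),\qquad\int_{\R^2}f(U)\,dX=1,\qquad U=-\frac1{2\pi}\log r\quad(r\ge1).
\]
For the patch, $f=\pi^{-1}\mathbf 1_{(0,\infty)}$. For a \emph{smooth core}, $f$ is smooth, nondecreasing, zero on $(-\infty,0]$, positive on $(0,\infty)$, and constant on a neighborhood of $[U(0),\infty)$. Put $\Omega(r):=-U'(r)/r$ and $d\nu:=f'(U)\,dX$. For the patch, this means $d\nu=2\,d\vartheta$ on $\partial B_1$, where $\Omega=1/(2\pi)$.

Let $\mathscr H$ consist of the functions in $L^2(\nu)$ with zero mean on circles about the origin. On $\mathscr H$ define the bounded self-adjoint operators
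\[
\mathcal G_0h:=-\frac1{2\pi}\log|\cdot|*(h\nu),\qquad\mathsf M_0:=I-\mathcal G_0,\qquad\mathsf T:=(-\ii\Omega\partial_\vartheta)^{-1}.
\]
We call the core \emph{admissible} if it has the following two properties.
\begin{enumerate}
\item[(A1)] Every bounded solution of $-\Delta\psi=\psi\nu$ is a combination of $\partial_1U$ and $\partial_2U$.
\item[(A2)] For some $\zeta_0>0$, the operator $\mathsf M_0-\zeta_0\mathsf T$ is Fredholm, and its kernel is spanned by $h_0=y_0(r)e^{2\ii\vartheta}$ with $y_0>0$.
\end{enumerate}
Condition (A2) says that the elliptical Kelvin mode is simple and isolated. After scaling the circulation to $\Gamma$, an admissible smooth core satisfies the hypotheses of \cite[Theorem~1.3]{DZ2}.

\begin{theorem}[Instability along the point-vortex curve]\label{T2}
Fix $g,\sigma,\Gamma>0$.
\begin{enumerate}
\item[(i)] The patch is admissible. Every continuous nonincreasing radial vorticity with integral one and support $\overline{B_1}$ is a uniform limit of the vorticities of admissible smooth cores.
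\item[(ii)] For each admissible core, $\mathscr C_{\rm reg}$ is the boundary $\eps=0$ of a connected analytic surface of waves with circulation $\Gamma$ and vorticity
\begin{equation}\label{law}
\omega=\Gamma\eps^{-2}f\bigl((\Psi-\Psi_0)/\Gamma\bigr),\qquad\Psi_0\text{ constant}.
\end{equation}
These waves are spectrally unstable outside the zero set of a nonzero analytic function on the surface.
\end{enumerate}
\end{theorem}

Thus no stability theorem can hold for the whole class of vorticity laws in \cite{DZ2}.

\smallskip\noindent\textit{Nonlinear instability.}
A flow near a patch wave is determined by the perturbations of the surface, of the surface potential and of the patch boundary. These coordinates are defined in Section~\ref{S6}. We measure them in
\[
\mathbb X^s:=H^{s+1}(\R)\times H^{s+1/2}(\R)\times H_0^s(\mathbb T),
\]
where the subscript indicates zero mean. A flow is \emph{$\delta$-close to the orbit} of the wave if one of its horizontal translates has coordinates of norm at most $\delta$ in $\mathbb X^s$.

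\begin{theorem}[Orbital instability]\label{T3}
Let a patch wave be spectrally unstable. For every sufficiently large integer $s$ there are $\delta>0$, times $T_i<\infty$, and initial perturbations tending to zero in $\mathbb X^s$, such that no solution of \eqref{euler} with the $i$th datum exists on $[0,T_i]$ and remains $\delta$-close to the orbit there.
\end{theorem}

We do not know whether the exceptional sets in Theorems~\ref{T1} and~\ref{T2} are empty. Our results approximate, but do not include, the power-law cores of \cite{DZ1}. Nonlinear instability is proved only for patches.

\subsection{Notation and conventions}
\begin{itemize}
\item Physical points are $p=(p_1,p_2)$, conformal points are $z=x+\ii y$, and $\R^2$ is identified with $\mathbb C$. A stream function $\psi$ has velocity $(\partial_2\psi,-\partial_1\psi)$ and vorticity $-\Delta\psi$.
\item We write $\widehat F(k)=\int e^{-\ii kx}F\,dx$ and $\langle k\rangle=(1+k^2)^{1/2}$. In Fourier multipliers, $D=-\ii\partial$. The norm of $H^s$ is $\|\cdot\|_s$, and inner products are linear in the first argument.
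\item Analytic means real analytic, and holomorphic means complex analytic.
\end{itemize}

\subsection{Organization of the paper}
Section~\ref{S2} constructs the steady waves with analytic dependence on all parameters. Section~\ref{S3} reduces the linearized problem to an equation on the core. Section~\ref{S4} continues the surface response across the real axis and determines its sign. Theorems~\ref{T1} and~\ref{T2} are proved in Section~\ref{S5}, and Theorem~\ref{T3} in Section~\ref{S6}.

\section{Analytic families of finite-core waves}\label{S2}

The regularization in \cite{DZ2} is of class $C^2$ in the parameters. We need analyticity, and we obtain it by using the streamlines of the core as unknowns.

\subsection{Admissible cores}

\begin{lemma}\label{cores}
Part {\rm(i)} of Theorem~\ref{T2} holds. For the patch and every $n\ge2$, the operator $\mathsf M_0-\frac{n-1}{2\pi}\mathsf T$ is Fredholm with kernel spanned by $e^{\ii n\vartheta}$.
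\end{lemma}

\begin{proof}
For the patch, $\mathsf M_0$ and $\mathsf T$ multiply $e^{\ii n\vartheta}$ by $1-1/|n|$ and $2\pi/n$. A bounded radial solution in (A1) has $\int\psi\,d\nu=0$, so it vanishes. This proves the assertions about the patch.

For a smooth core put $\mu:=-d(f(U(r)))$, a positive measure on $(0,1]$. Then
\[
\Omega(r)=\frac12\int\min\{1,s^2/r^2\}\,d\mu(s),\qquad d\nu=\Omega^{-1}d\mu\,d\vartheta.
\]
Let $G_n$ be the operator on $L^2(\mu)$ with kernel $(2|n|)^{-1}\min\{r/s,s/r\}^{|n|}$, and let $C_n:=\Omega-G_n$. We have
\[
(\mathsf M_0-\zeta\mathsf T)(\Omega ye^{\ii n\vartheta})=e^{\ii n\vartheta}(C_n-\zeta/n)y.
\]
Since $G_1r=\Omega r$, Schur's test gives $C_1\ge0$. The kernels satisfy $G_n\le G_2\le G_1/2$ for $|n|\ge2$. Hence $C_n\ge c_2:=\inf\operatorname{spec}C_2>0$ for these $n$. Let $\psi_0$ solve $d(r\psi_0')=-\Omega^{-1}\psi_0\,d\mu$ with $\psi_0=1$ near $r=0$. We claim that the core is admissible, with $\zeta_0=2c_2$, if
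\begin{equation}\label{crit}
c_2<\Omega(1),\qquad2c_2\notin\Omega(\supp\mu),\qquad\psi_0'(1^+)\ne0.
\end{equation}

The operators $C_n-\zeta_0/n$ are uniformly positive for $n\ge3$ and $n\le-1$. Since $\Omega$ is nonincreasing, the first condition places $c_2$ below the essential spectrum of $C_2$. As the kernel of $G_2$ is positive, $c_2$ is a simple eigenvalue with a positive eigenfunction.

For $n=1$ and $\zeta\notin\Omega(\supp\mu)$, the operator $C_1-\zeta$ is Fredholm. If $(C_1-\zeta)y=0$, then $G_1y$ and $r(\Omega-\zeta)$ both solve
\[
-d(r\psi')+r^{-1}\psi\,dr=(\Omega-\zeta)^{-1}\psi\,d\mu,
\]
and both are multiples of $r$ near zero. So $G_1y$ is a multiple of $r(\Omega-\zeta)$. As $G_1y$ decays at infinity, either $y=0$, or $\zeta=0$ and $y$ is a multiple of $r$. This proves (A2), and it proves (A1) for nonradial solutions. The last condition in \eqref{crit} excludes radial ones.

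The conditions \eqref{crit} also make sense when $\mu$ consists of $N\ge2$ atoms at $r_1<\dots<r_N=1$, and they are unchanged if $\mu$ is multiplied by a constant. The first condition then always holds, because the last diagonal entry of $C_2$ is less than $\Omega(1)$. The quantities in the other two are analytic in the positions and masses.

These quantities also change little when each atom is spread over a short interval ending at it. For $c_2$, freeze $\Omega$ and $G_2$ on these intervals. This changes $C_2$ little in norm, and it gives the direct sum of the atomic matrix and multiplications by the numbers $\Omega(r_l)>c_2$.

For $\mu=\delta_{1/\sqrt2}+\delta_1$ we find
\[
\Omega(\supp\mu)=\{1,\tfrac34\},\qquad C_2=\frac18\begin{pmatrix}6&-1\\-1&4\end{pmatrix},\qquad2c_2=\frac{5-\sqrt2}4,
\]
and $\psi_0'(1^+)=-1-\frac43(1-\frac12\log2)$. So \eqref{crit} holds. By splitting these two atoms, it holds for some measure with $N$ atoms, for each $N\ge2$. By analyticity it holds for a dense set of such measures.

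Finally, approximate the given vorticity by a staircase with small steps, and perturb the staircase so that \eqref{crit} holds. Spread its atoms into smooth bumps, with $1\in\supp\mu$, and normalize the circulation. Since $U'<0$ for $r>0$, the resulting vorticity is a smooth function $f$ of $U$.
\end{proof}

\subsection{Analytic regularization}
Fix an admissible core, and an annulus $\mathbb A=\{r_0\le r\le1\}$ with $0<r_0<1$ such that $f(U)$ is constant for $r\le r_0$. We extend functions $\rho\in C^1(\mathbb A)$ to $C^1(\overline{B_1})$ by a fixed linear operator that commutes with rotations and reflections. For small $\rho$ and small $\eps\in\mathbb C$, set
\[
\chi(X):=(1+\rho(X))X,\qquad\zz:=-\ii a+\frac\eps\alpha\chi,\qquad j:=\alpha^{-2}|Z'(\zz)|^2\det\nabla\chi.
\]
Complex values of $\eps$ serve only to record rotations. For $\eps>0$, we assign the vorticity $\Gamma\eps^{-2}f(U(X))$ to the point $Z(\zz(X))$, so that $dp=\eps^2j\,dX$. We solve, for $(\rho,m,\lambda)\in C^1(\mathbb A)\times\R\times\R^2$,
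\begin{equation}\label{core}
\begin{gathered}
\frac W\Gamma(\Im\zz+a)+\frac1{2\pi}\int_{B_1}\log\frac{|\zz-\overline{\zz(X')}|}{2a|\chi-\chi(X')|}\,(f(U)j)(X')\,dX'=U+m+\lambda\cdot X\quad\text{on }\mathbb A,\\
\int_{B_1}f(U)j\,dX=1,\qquad\int_{\mathbb A}\rho X\,dX=0.
\end{gathered}
\end{equation}
When $\lambda=0$, the first equation says that $\Psi\circ\zz=\Gamma U+\Psi_0$ on $\mathbb A$, for a constant $\Psi_0$.

\begin{lemma}\label{reg}
Locally in $(Y,a,W)$ and for small $\eps$, system \eqref{core} has a unique small solution. It is analytic in $(Y,a,W/\Gamma,\eps)$, vanishes at $\eps=0$, and satisfies
\begin{equation}\label{rot}
\zz_{\eps e^{\ii\beta}}(X)=\zz_\eps(e^{\ii\beta}X).
\end{equation}
For real $\eps$ it is symmetric, $\lambda_1=0$, and $P_\eps:=\Gamma\alpha\lambda_2/\eps$ is analytic with $P_0=P$. If $Y=0$, then $\rho=O(\eps^2)$.
\end{lemma}

\begin{proof}
Write $|\chi(X)-\chi(X')|^2=|X-X'|^2(1+\mathsf d)$. Then $\mathsf d$ is a polynomial in $\rho$, and
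\[
|\mathsf d|+|X-X'||\nabla_X\mathsf d|\le C\|\rho\|_{C^1}.
\]
Since $|X-X'|^{-1}$ is integrable, the series for $\log(1+\mathsf d)$ shows that \eqref{core} is analytic with values in $C^1(\mathbb A)\times\R^3$.

At $\eps=0$ the system has the zero solution. With $h:=r^2\Omega\rho$, its linearization there is
\[
(h,m,\lambda)\longmapsto\Bigl(\mathcal G_0h-h-m-\lambda\cdot X,\ \int h\,d\nu,\ \int_{\mathbb A}\rho X\,dX\Bigr).
\]
The volume or single-layer potential $\mathcal G_0$ maps $C^1(\mathbb A)$ into $C^{1,1/2}(\mathbb A)$, so this operator is Fredholm of index zero. Moreover,
\begin{equation}\label{pair}
\mathcal G_0\partial_lU=\partial_lU,\qquad\int\partial_lU\,d\nu=0,\qquad\int X_k\partial_lU\,d\nu=-\delta_{kl}.
\end{equation}
Pairing a kernel element with $\nabla U\,d\nu$ gives $\lambda=0$. By (A1), $h=\mathcal G_0h-m$ is then a combination of the $\partial_lU$, and the last constraint makes it zero. The implicit function theorem applies. Uniqueness gives \eqref{rot} and the reflection symmetry.

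At $\eps=0$ we have $\partial_\eps j=-2b\alpha^{-2}X_2$. Thus the partial $\eps$-derivative of the left side of the first equation is
\[
\frac1{\Gamma\alpha}\Bigl(W-\frac\Gamma{4\pi a}\Bigr)X_2+\frac b{\pi\alpha^2}\log|\cdot|*(X_2f(U)).
\]
Pair this with $\partial_2U\,d\nu$, and use \eqref{pair} together with
\[
\int X_2f(U)\partial_2U\,dX=-\pi\int_0^1(rU')(rU')'\,dr=-\frac1{8\pi}.
\]
The result is $\partial_\eps\lambda_2=P/(\Gamma\alpha)$. If $Y=0$, then $b=0$ and the displayed derivative is a multiple of $X_2$. It is absorbed by $\lambda_2$, so $\partial_\eps\rho=0$.
\end{proof}

Let $B_\eps$ be the left side of \eqref{bern} for this vorticity. Then $\mathscr F_\eps:=(B_\eps,P_\eps)$ is analytic in $(Y,a,W,\eps)$, and $\mathscr F_0=\mathscr F$. Its zeros with small $\eps>0$ are waves.

These waves satisfy \eqref{law}. Indeed, $\Psi_0>0$ because it grows like $\log(1/\eps)$. The maximum principle then gives $\Psi<\Psi_0$ outside the core, and $\Psi\ge\Psi_0+\Gamma U(r_0)$ inside the annulus.

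Along $\mathscr C_{\rm reg}\times\{0\}$, the zeros of $\mathscr F_\eps$ form an analytic surface on which $\eps$ has no critical point. We write $\mathscr M_{\rm reg}$ for the part $\eps>0$ of a collar of $\mathscr C_{\rm reg}$ in this surface. It is connected, and we may take it as thin as we wish.

\subsection{The slow waves}
For small $W$ we measure length in units of $a_0(W)$ and time in units of $\sqrt{a_0(W)/g}$, and keep the same letters. In these \emph{scaled units},
\[
g=1,\qquad\Gamma=4\pi W,\qquad\mathfrak w:=W^2/\sigma.
\]
In terms of the original parameters, the scaled surface tension is $\sigma/(ga_0^2)$ and $\mathfrak w=\Gamma W/(4\pi\sigma)$. Hence the scaled $W$, $\sigma$ and $\mathfrak w$ all tend to zero with the original speed. We may assume that $\sigma\le1$. Let $\mathsf U_\theta F(x):=F(e^\theta x)$.

\begin{lemma}\label{slow}
For each admissible core there are $W_0,\delta_0>0$ such that $\mathscr F_\eps=0$ has an analytic family of solutions parametrized by $\mathscr S$. It extends analytically to $\eps=0$, where it is the branch of \cite{DZ1}. In scaled units,
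\[
\|Y\|_8=O(\mathfrak w),\qquad a=1+O(\mathfrak w+\eps).
\]
The functions $\mathsf U_\theta Y$ and $\mathsf U_\theta(q-W)$ extend holomorphically to a fixed disk about $\theta=0$, analytically in the parameters. There they are $O(W^2)$ and $O(W)$ in $H^6$, respectively.
\end{lemma}

\begin{proof}
The functions $q/W$ and $P_\eps/W$ depend only on $(Y,a,\eps)$. Equation \eqref{bern} reads
\begin{equation}\label{sb}
Y+\sigma(1-\sigma\partial_x^2)^{-1}\Bigl[\kappa(Y)+Y''+\frac{\mathfrak w}2\Bigl(\frac{(q/W)^2}{\ell^2}-1\Bigr)\Bigr]=0.
\end{equation}
The multiplier is bounded from $H^6$ to $H^8$, uniformly in $\sigma$, and $\kappa(Y)+Y''$ vanishes to second order. Also $P_0/W=1-1/a-b/\alpha$. At $\mathfrak w=\eps=0$, the system has the solution $(Y,a)=(0,1)$, and its derivative there is triangular, invertible and independent of $\sigma$. The implicit function theorem gives the family and the first two estimates. By uniqueness and \cite[(3.1)--(3.2)]{DZ2}, it contains the point-vortex branch.

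For real $\theta$, the function $\mathsf U_\theta Y$ solves \eqref{sb} with $\partial_x$, $|D|$ and $q$ replaced by $e^{-\theta}\partial_x$, $e^{-\theta}|D|$ and $\mathsf U_\theta q$. The Poisson integral for $q/W-1$ shows that its dilation is holomorphic and bounded in $H^6$ for small complex $\theta$. The dilated equation is therefore solved by a uniform contraction in complex $H^8$. Its solution is holomorphic, is $O(\mathfrak w)$, and equals $\mathsf U_\theta Y$ for real $\theta$. The multiplier has norm $O(\sigma)$ on $H^6$, which gives the bound $O(\sigma\mathfrak w)=O(W^2)$.
\end{proof}

\section{The linearized problem}\label{S3}

From now on, a \emph{family} is an analytic family of patch waves or one of the families of Section~\ref{S2}. For the waves of Section~\ref{S2}, the identity $\Psi\circ\zz=\Gamma U+\Psi_0$ shows that particles in $\mathbb A$ move on circles with angular velocity $\Gamma\Omega/(\eps^2j)$. For a general patch wave, we define $j>0$ on $\partial B_1$ by this property.

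In both cases, $j\in C^0$ and $\mathsf U_\theta(q-W)\in H^8$ are analytic in $(\theta,\pp)$ for small $\theta$. For a general patch this follows from Green's formula. It turns the area integrals for $q$ and $\nabla\Psi\circ\zz$ into contour integrals, in which the only singular factor is the bounded difference quotient $(\overline{Z(z)}-\overline{Z(z')})/(z-z')$.

\subsection{The equations}
We take the vorticity perturbation to be the image of $h\,d\nu$ under $Z\circ\zz$, with $h\in\mathscr H$. Near the surface, the velocity perturbation has a potential, whose trace in conformal coordinates we call $\varphi$. Put
\begin{gather*}
e_z(x):=\frac1\pi\Re\frac1{x-z},\qquad\mathcal Eh:=\int e_{\zz(X)}h(X)\,d\nu,\qquad(\mathcal E^*\varphi)(X):=\int_\R e_{\zz(X)}\varphi\,dx,\\
(\mathcal Gh)(X):=-\frac1{2\pi}\int\log\bigl(|\zz(X)-\zz(X')||\zz(X)-\overline{\zz(X')}|\bigr)h(X')\,d\nu(X').
\end{gather*}
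The perturbation $\psi$ of the stream function is the Neumann potential of the vorticity perturbation plus the harmonic conjugate of the extension of $\varphi$. Hence
\[
\psi\circ\zz=\mathcal Gh+\mathcal E^*\varphi,\qquad-\partial_x\psi|_{y=0}=|D|\varphi+\mathcal Eh.
\]

Let $N/\ell$ be the normal displacement of the surface. It changes the curvature by $-(\partial_s^2+\kappa^2)(N/\ell)$, where $\partial_s=\ell^{-1}\partial_x$. The steady tangential velocity is $q/\ell$, and the normal derivative of $|v|^2/2$ is $-\kappa q^2/\ell^2$. The linearized kinematic and Bernoulli conditions are therefore
\begin{equation}\label{lins}
N_t+(VN)'=|D|\varphi+\mathcal Eh,\qquad\varphi_t+V\varphi'+\mathcal AN=0,
\end{equation}
where
\[
V:=\frac q{\ell^2},\qquad\mathcal A:=-\sigma\ell^{-1}\partial_x\ell^{-1}\partial_x\ell^{-1}+c,\qquad c:=\frac{g(1+|D|Y)}{\ell^2}-\frac{\kappa q^2}{\ell^3}-\frac{\sigma\kappa^2}\ell.
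\]
For a smooth core, the linearized vorticity equation is $(h/j)_t+v\cdot\nabla(h/j-\psi)=0$, that is,
\begin{equation}\label{linc}
h_t+\Gamma\eps^{-2}\Omega\,\partial_\vartheta\bigl(h/j-\mathcal Gh-\mathcal E^*\varphi\bigr)=0.
\end{equation}
For a patch, $\omega_*^{-1}h\,d\nu$ is the area swept out by the boundary, and \eqref{linc} is its linearized kinematic condition.

\subsection{Reduction to the core}
For $w=(N,\varphi)$ define the symmetric operators
\[
\mathsf Lw:=\bigl(\mathcal AN+V\varphi',\,-(VN)'+|D|\varphi\bigr),\qquad\mathsf Sw:=(\ii\varphi,-\ii N).
\]
For solutions proportional to $e^{-\ii\tau t}$, system \eqref{lins} becomes $(\mathsf L-\tau\mathsf S)w=-(0,\mathcal Eh)$. Suppose that
\begin{equation}\label{map}
\mathsf L-\tau\mathsf S:H^2\times H^{3/2}\longrightarrow L^2\times H^{1/2}
\end{equation}
is invertible. We then define the \emph{surface response} by
\[
\mathsf Q_\tau(e,e'):=\int_\R\varphi e'\,dx,\qquad(N,\varphi)=(\mathsf L-\tau\mathsf S)^{-1}(0,e).
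\]
Define operators on $\mathscr H$ by
\[
\langle\mathsf Mh,h'\rangle:=\langle h/j-\mathcal Gh,h'\rangle,\qquad\langle\mathcal R(\tau)h,h'\rangle:=\mathsf Q_\tau(\mathcal Eh,\mathcal E\overline{h'}).
\]
Equation \eqref{linc} becomes
\begin{equation}\label{pencil}
\bigl(\mathsf M+\mathcal R(\tau)-\eps^2\Gamma^{-1}\tau\mathsf T\bigr)h=0.
\end{equation}
If $\Im\tau>0$, \eqref{map} is invertible, and \eqref{pencil} has a solution $h\ne0$, then $\tau$ is an unstable frequency.

The operator $\mathsf M$ is self-adjoint. By the logarithmic series used in Lemma~\ref{reg}, it is analytic along every family. For the waves of Section~\ref{S2}, it extends analytically to $\eps=0$ with value $\mathsf M_0$, because additive constants in the kernel of $\mathcal G$ do not act on $\mathscr H$.

\section{The surface response}\label{S4}

In this section we include the point-vortex waves $\eps=0$ in the families of Section~\ref{S2}.

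\subsection{Analyticity under dilations}
For small $\mathsf r>0$, let $\mathfrak A$ be the Banach space with norm
\[
\|F\|_{\mathfrak A}:=\sum_{l\ge0}\frac{\mathsf r^l}{l!}\|(x\partial_x)^lF\|_3.
\]
Suppose that $\mathsf U_\theta F_\pp\in H^3$ is analytic in $(\theta,\pp)$ near $(0,\pp_0)$. By Cauchy's estimates, $F_\pp\in\mathfrak A$ is then analytic near $\pp_0$, provided $\mathsf r$ is small. This applies to $z\mapsto e_z$, so $\mathcal E:\mathscr H\to\mathfrak A$ is analytic along every family. The next lemma shows that it also applies to the coefficients of $\mathsf L$. Its proof is a version of Angenent's parameter trick \cite{An}.

\begin{lemma}\label{dil}
Near any member $\pp_0$ of a family, $\mathsf U_\theta Y\in H^8$ is analytic in $(\theta,\pp)$ for small $\theta$. Hence $\ell-1$, $V-W$ and $c-g$ are analytic in $\pp$ with values in $\mathfrak A$, and $x\ell'\in H^7$.
\end{lemma}

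\begin{proof}
By \cite[Lemma~2.6]{DZ2}, the operator $D_YB:H^8_{\rm e}\to H^6_{\rm e}$ is Fredholm of index zero whenever $\inf(1+|D|Y)>0$, $a>0$ and $0<W<c_{\min}$. Replacing the point-vortex $q$ by ours adds first-order terms with decaying coefficients, which are compact. By density, we can make the resulting operator invertible by adding an operator of the form
\[
KY=\sum_{l=1}^m\phi_l\int Y\psi_l\,dx,
\]
where $\phi_l\in H^6_{\rm e}$ and each $\psi_l$ is a polynomial times $e^{-x^2}$.

Let $B^\theta(\,\cdot\,;\pp)$ be the left side of \eqref{bern} with $\partial_x$, $|D|$ and $q$ replaced by $e^{-\theta}\partial_x$, $e^{-\theta}|D|$ and $\mathsf U_\theta q_\pp$. The function $\widetilde Y=\mathsf U_\theta Y_\pp$ is continuous in $(\theta,\pp)$ and solves
\[
B^\theta(\widetilde Y;\pp)+K\widetilde Y=\sum_l\phi_le^{-\theta}\int Y_\pp(x)\psi_l(e^{-\theta}x)\,dx.
\]
Both sides are analytic in $(\widetilde Y,\theta,\pp)$. The implicit function theorem shows that $\widetilde Y$ is analytic.
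\end{proof}

\subsection{Continuation across the continuous spectrum}

\begin{proposition}\label{resp}
\leavevmode
\begin{enumerate}
\item[(i)] For each member $\pp_0$ of a family, there are a neighborhood of $\pp_0$ and a sector $\Sigma=\{|\tau|>R,\ |\arg\tau|<\theta_0/4\}$ with the following properties. The operator \eqref{map} is invertible for $\tau\in\Sigma$ with $\Im\tau>0$. As a bilinear form on $\mathfrak A$, the response $\mathsf Q_\tau$ extends holomorphically to $\Sigma$. The extension is uniformly bounded and jointly analytic in $(\tau,\pp)$.
\item[(ii)] For the slow waves in scaled units, and for small $W_0$, this holds uniformly on $\mathscr S$ with $R=1$. Moreover, $\mathsf Q_\tau=\mathsf Q_\tau^\flat+O(\mathfrak w^{1/2})$ on $\Sigma$, where $\mathsf Q^\flat_\tau$ is the continuation from $\Im\tau>0$ of
\begin{equation}\label{flat}
\mathsf Q^\flat_\tau(e,\overline e)=\frac1{2\pi}\int_\R\frac{(1+\sigma k^2)|\widehat e(k)|^2}{|k|(1+\sigma k^2)-\tau^2}\,dk.
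\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The deformation.} Using the wave $\pp_0$, set
\[
\mathsf v(x):=\frac1{\ell(x)}\int_0^x\ell\,dx',\qquad\gamma_\theta(x):=x+\theta\mathsf v(x).
\]
The field $\mathsf v$ generates dilations of arclength. We have $\mathsf v/x\in W^{6,\infty}$, and $\mathsf v'-1=-(\mathsf v/x)(x\ell')/\ell\in H^6$ by Lemma~\ref{dil}. For $F\in\mathfrak A$, the series
\[
F\circ\gamma_\theta=\sum_{l\ge0}\frac{[\log(1+\theta\mathsf v/x)]^l}{l!}(x\partial_x)^lF
\]
converges in $H^3$ and extends the composition holomorphically to small complex $\theta$.

For real $\theta$, change the unknowns to $(\gamma_\theta'N\circ\gamma_\theta,\varphi\circ\gamma_\theta)$ and the right side $(e_1,e_2)$ to $(e_1\circ\gamma_\theta,\gamma_\theta'e_2\circ\gamma_\theta)$. This preserves $\mathsf S$. It transforms $\mathsf L$ into the operator $\mathsf L_\theta$ in which $\ell$, $V$, $c$ and $|D|$ are replaced by
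\[
\ell_\theta:=\gamma_\theta'\,\ell\circ\gamma_\theta,\qquad\frac{V\circ\gamma_\theta}{\gamma_\theta'},\qquad\frac{c\circ\gamma_\theta}{\gamma_\theta'},\qquad|D|+K_\theta.
\]
Here $K_\theta$ has the kernel
\[
-\frac1\pi\partial_x\partial_{x'}\log(1+\theta d),\qquad d(x,x'):=\int_0^1\mathsf v'(x'+t(x-x'))\,dt.
\]
Each derivative of $d$ of order $l\in\{1,2,3\}$ is bounded. By Plancherel's theorem in $x'$ at fixed $x-x'$, its $L^2(\R^2)$ norm is at most $C\|\mathsf v'-1\|_{l-1/2}$. Hence $K_\theta:L^2\to H^1$ is Hilbert--Schmidt and holomorphic in $\theta$. So $\mathsf L_\theta$ is holomorphic in $\theta$ and analytic in $\pp$, as a map between the spaces in \eqref{map}.

\emph{Invertibility at $\theta=\ii\theta_0$.} At $\pp_0$ we have $(\mathsf v\ell)'=\ell$, so $\ell_\theta=\ell(1+\theta+O(\theta^2))$ uniformly in $x$. Fix $\theta_0$ small and then $\pp$ near $\pp_0$, so that $\theta_0/2\le\arg\ell_{\ii\theta_0}\le2\theta_0$. Then
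\begin{equation}\label{arg}
\theta_0\le\arg(\tau^2\ell_\theta^3)\le7\theta_0\qquad(\theta=\ii\theta_0,\ \tau\in\Sigma).
\end{equation}
Consider first the principal system
\[
\sigma\ell_\theta^{-3}\langle D\rangle^2N-\ii\tau\varphi=e_1,\qquad\langle D\rangle\varphi+\ii\tau N=e_2.
\]
Eliminating $N$ gives
\[
\sigma\langle D\rangle^3\varphi-\tau^2\ell_\theta^3\varphi=\sigma\langle D\rangle^2e_2-\ii\tau\ell_\theta^3e_1.
\]
By \eqref{arg}, the modulus of the quadratic form on the left is at least a fixed multiple of $\|\varphi\|_{3/2}^2+|\tau|^2\|\varphi\|_0^2$. The Lax--Milgram theorem and the two equations give a unique solution, with
\[
\|w\|_{(\tau)}:=\|N\|_2+|\tau|\|N\|_{1/2}+\|\varphi\|_{3/2}+|\tau|\|\varphi\|_0\le C(\|e_1\|_0+\|e_2\|_{1/2}).
\]
The remaining terms of $\mathsf L_\theta w$ are bounded by $C(\|N\|_{3/2}+\|\varphi\|_1)\le C|\tau|^{-1/3}\|w\|_{(\tau)}$. For large $R$, the operator $\mathsf L_{\ii\theta_0}-\tau\mathsf S$ therefore has a uniformly bounded inverse on $\Sigma$.

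\emph{Return to $\theta=0$.} Let $\tau\in\Sigma$ with $\Im\tau>0$, and let $\theta\in[0,\ii\theta_0]$. The constant-coefficient limit of $\mathsf L_\theta-\tau\mathsf S$ at infinity has determinant
\[
\Lambda(\xi)^2-(\tau\mp W\xi)^2,\qquad\xi:=\frac{|k|}{1+\theta},\qquad\Lambda(\xi):=\sqrt{g\xi+\sigma\xi^3}.
\]
If this vanishes and $R$ is large, then $|\xi|$ is large. For large $\xi$ of small argument,
\begin{equation}\label{group}
\Re\Lambda(\xi)>W|\xi|,\qquad\Re\Lambda'(\xi)>W.
\end{equation}
The first inequality forces $\tau=\Lambda(\xi)\pm W\xi$. Integrating the second from $\Re\xi$ to $\xi$, and using $\Im\xi\le0$, gives $\Im\tau\le0$. This is a contradiction, so the limiting operator is invertible.

Multiply the first row of $\mathsf L_\theta-\tau\mathsf S$ by $\ell_\theta^3(1+\theta)^{-3}$. The result differs from the limiting operator by $K_\theta$ and by lower-order terms with decaying coefficients, all of which are compact. So $\mathsf L_\theta-\tau\mathsf S$ is Fredholm for $\theta$ in a connected neighborhood of $[0,\ii\theta_0]$. By the analytic Fredholm theorem, it is invertible there outside a discrete set. It is therefore invertible for some real $\theta$, and hence for $\theta=0$.

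For $e,e'\in\mathfrak A$ put $e_\theta:=\gamma_\theta'\,e\circ\gamma_\theta$, and similarly for $e'$. The function
\[
\theta\longmapsto\int_\R\bigl[(\mathsf L_\theta-\tau\mathsf S)^{-1}(0,e_\theta)\bigr]_2\,e'_\theta\,dx
\]
is meromorphic, and it equals $\mathsf Q_\tau(e,e')$ for real $\theta$. So it is constant. Its value at $\ii\theta_0$ is defined for all $\tau\in\Sigma$, and this proves (i).

\emph{The slow waves.} We now take $\mathsf v(x)=x$, so that $K_\theta=0$. Lemma~\ref{slow} allows a fixed $\theta_0$, and it gives $\ell-1,\,c-1=O(W^2)$ and $V-W=O(W)$ in $\mathfrak A$. Let $\mathsf L^\flat_\theta$ be the operator with $\ell=c=1$ and $V=0$. At $\theta=\ii\theta_0$, the inverse of $\mathsf L^\flat_\theta-\tau\mathsf S$ has symbol
\[
\frac1{A|k|-\tau^2}\begin{pmatrix}|k|&\ii\tau\\-\ii\tau&A\end{pmatrix},\qquad A:=\frac1{1+\theta}+\frac{\sigma k^2}{(1+\theta)^3}.
\]
The arguments of $A$ and $\tau^2$ are separated, and $|\tau|>1$. Hence $|A|k|-\tau^2|\gtrsim|A|\langle k\rangle+|\tau|^2$. Also $|A|\gtrsim\sigma\langle k\rangle^2$. The inverse is therefore uniformly bounded for the norms
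\[
\sigma^{1/2}\|N\|_2+\|\varphi\|_{3/2}\qquad\text{and}\qquad\sigma^{-1/2}\|e_1\|_0+\|e_2\|_{1/2}.
\]
In these norms, $\mathsf L_\theta-\mathsf L_\theta^\flat=O(W^2/\sigma+W/\sigma^{1/2})=O(\mathfrak w^{1/2})$. A Neumann series gives the inverse and the error estimate.

Finally, $\Re\Lambda(\xi)/|\xi|$ and $\Re\Lambda'(\xi)$ are at least a fixed multiple of $\sigma^{1/4}$ for all $\xi\ne0$ of small argument, whereas $W\le\mathfrak w^{1/2}\sigma^{1/4}$. So \eqref{group} holds for all such $\xi$, and the return to $\theta=0$ is unchanged.
\end{proof}

\subsection{The sign of the response}
The form of $\mathsf L$ may be indefinite at large amplitude. We show that this does not affect the sign of the response on the real axis. The argument comes from the theory of generalized Nevanlinna functions \cite{KL}.

\begin{lemma}\label{sign}
In both cases of Proposition~\ref{resp}, $\Im\mathsf Q_\tau(e,\overline e)\ge0$ for all real $\tau\in\Sigma$ and all $e\in\mathfrak A$.
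\end{lemma}

\begin{proof}
We first show that $\mathsf L$ has finite negative index. Completing the square in $\varphi$ gives
\[
\langle\mathsf Lw,w\rangle\ge\mathfrak q[N]:=\langle\mathcal AN,N\rangle-\langle|D|(VN),VN\rangle.
\]
If $\mathfrak q$ had infinite negative index, there would be an $H^1$-orthonormal sequence with $\mathfrak q[N_l]<0$. It tends to zero in $L^2_{\rm loc}$. With $\widetilde N_l:=\ell^{-3/2}N_l$, the decay of the coefficients gives
\[
\mathfrak q[N_l]=\bigl\langle(g+\sigma D^2-W^2|D|)\widetilde N_l,\widetilde N_l\bigr\rangle+o(1).
\]
The main term has a positive lower bound because $W<c_{\min}$. This is a contradiction.

For $\Im\tau>0$, put $w_\tau:=(\mathsf L-\tau\mathsf S)^{-1}(0,e)$ and $F(\tau):=\tau\mathsf Q_\tau(e,\overline e)$. The symmetry of $\mathsf L$ and $\mathsf S$ gives
\[
\langle\mathsf Lw_\tau,w_{\tau'}\rangle=\frac{F(\tau)-\overline{F(\tau')}}{\tau-\overline{\tau'}}.
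\]
Suppose that $\Im F<0$ at a real point of $\Sigma$. Then this holds at any number $m$ of distinct real points $t_1,\dots,t_m$. Consider the matrix of $\mathsf L$ on the vectors $w_{t_l+\ii\delta}$. As $\delta\downarrow0$, its diagonal entries tend to $-\infty$ and its other entries stay bounded. So $\mathsf L$ has negative index at least $m$, which is impossible for large $m$.
\end{proof}

\section{Kelvin frequencies and spectral instability}\label{S5}

\subsection{Construction of the frequencies}
We solve \eqref{pencil} by first freezing the argument of $\mathcal R$:
\begin{equation}\label{frozen}
\bigl(\mathsf M+\mathcal R(\tau)-\eps^2\Gamma^{-1}\tau'\mathsf T\bigr)h=0.
\end{equation}
We call an eigenvalue $\tau'$ \emph{simple} if this operator is Fredholm of index zero, its kernel is spanned by one vector $h$, and $\mathsf Th$ is not in its range. By the implicit function theorem, a simple eigenvalue is holomorphic in $\tau$ and analytic in $\pp$.

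\begin{lemma}\label{fix}
Let $\mathbb D\subset\Sigma$ be a closed disk with real center $\tau^0$ and radius $d$. Suppose that, for every $\tau\in\mathbb D$, problem \eqref{frozen} has exactly one eigenvalue $\mathsf t(\tau)$ in $\mathbb D$. Suppose also that it is simple, that $|\mathsf t(\tau)-\tau^0|\le\delta d$ with $\delta\le1/10$, and that its eigenvector satisfies $\langle\mathsf Th,h\rangle>0$.

Then \eqref{pencil} has a nonzero solution for exactly one $\tau_*\in\mathbb D$. This frequency depends analytically on the wave, and $\Im\tau_*\ge0$. More precisely,
\begin{equation}\label{im}
\Im\tau_*=(1+O(\delta))\,\frac\Gamma{\eps^2}\,\frac{\Im\mathsf Q_{\Re\tau_*}(\mathcal Eh,\overline{\mathcal Eh})}{\langle\mathsf Th,h\rangle},
\end{equation}
where $h$ is the eigenvector of \eqref{frozen} at $\tau=\Re\tau_*$. If $\Im\tau_*>0$, then $\tau_*$ is an unstable frequency.
\end{lemma}

\begin{proof}
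By Cauchy's estimate, $|\mathsf t'|\le2\delta$ on the concentric disk of radius $d/2$. So $\mathsf t$ has a unique fixed point $\tau_*$, which is analytic in $\pp$, and
\[
|\Im\tau_*-\Im\mathsf t(\Re\tau_*)|\le2\delta|\Im\tau_*|.
\]
Pairing \eqref{frozen} with $h$ and taking imaginary parts now gives \eqref{im}, with a positive prefactor. Lemma~\ref{sign} gives the sign. The last assertion follows from the invertibility of \eqref{map} in Proposition~\ref{resp}.
\end{proof}

We verify the hypotheses in two situations: a fixed mode of a small core, and the high modes of an arbitrary patch. In the first, $(\zeta_0,h_0)$ is either the pair in (A2), with $n=2$, or the pair $(\frac{n-1}{2\pi},e^{\ii n\vartheta})$ for the patch. We normalize eigenvectors by $\langle h-h_0,h_0\rangle=0$.

\begin{lemma}\label{small}
For the waves of Section~\ref{S2}, let $\mathbb D=\{|\eps^2\tau/\Gamma-\zeta_0|\le d_0\}$ with $d_0$ small and fixed. If $\eps$ is small and $\mathbb D\subset\Sigma$, then Lemma~\ref{fix} applies with $\delta=O(\eps)$. This is locally uniform along $\mathscr C_{\rm reg}$, and uniform for the slow waves in scaled units. The eigenvector satisfies $h=h_0+O(\eps)$ and
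\begin{equation}\label{comp}
\|\mathcal Eh-\mathcal E\widetilde h\|_{\mathfrak A}\le C\eps^2\|\mathcal Eh\|_{\mathfrak A},
\end{equation}
where $\widetilde h$ is the eigenvector of \eqref{frozen} with $\mathcal R$ omitted.
\end{lemma}

\begin{proof}
Elements of $\mathscr H$ have zero mass, so $\|\mathcal E\|=O(\eps)$. Hence $\|\mathcal Rh\|\le C\eps\|\mathcal Eh\|_{\mathfrak A}$, and $\mathsf M+\mathcal R=\mathsf M_0+O(\eps)$. The operator $\mathsf M_0-\zeta_0\mathsf T$ is self-adjoint and Fredholm, and $\langle\mathsf Th_0,h_0\rangle>0$. Therefore
\[
(h,\zeta)\longmapsto\bigl((\mathsf M_0-\zeta\mathsf T)h,\langle h,h_0\rangle\bigr)
\]
has an invertible derivative at $(h_0,\zeta_0)$. Every eigenvector with eigenvalue in $\mathbb D$ is close to a multiple of $h_0$. The inverse function theorem gives the hypotheses of Lemma~\ref{fix}, together with $\|h-\widetilde h\|\le C\|\mathcal Rh\|$. This implies \eqref{comp}.
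\end{proof}

For the slow patch waves, let $\mathscr S_n\subset\mathscr S$ be the set where $n\Gamma>20\eps^2$ in scaled units. For each speed it is an interval of $\eps$ starting at zero. So the sets $\mathscr S_n$ are open and connected, and they increase to $\mathscr S$.

\begin{lemma}\label{high}
For patch waves, set $\tau_n^0:=n\Omega_*-\omega_*/2$. Lemma~\ref{fix} applies on $\mathbb D=\{|\tau-\tau_n^0|\le\Omega_*/2\}$, with $\delta=O(1/n)$, for all $n\ge n_0$. One $n_0$ works on any compact subset of an analytic family. One $n_0$ also works for all slow waves, provided that the wave lies in $\mathscr S_n$.
\end{lemma}

\begin{proof}
Parametrize the patch boundary by the angle $\beta$ that increases at the constant rate $\Omega_*$ along the flow. Since $\nabla\Psi\in C^{1/2}$, this parametrization is of class $C^{1,1/2}$. If the boundary is of class $C^{l,1/2}$, then so is the velocity on it, by the Schauder estimates for layer potentials. The parametrization is then of class $C^{l+1,1/2}$. So it is smooth. Its derivatives, its chord--arc constant and the ratio $\omega_*/\Omega_*$ are uniformly bounded on compact subsets of a family. The same is true on $\mathscr S$ after magnifying the patch by $1/\eps$.

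Write $h\,d\nu=\omega_*\xi\,d\beta$. The kernel $-\frac1{2\pi}\log|e^{\ii\beta}-e^{\ii\beta'}|$ acts as $(2|D|)^{-1}$ on $L^2_0(\mathbb T)$. Thus \eqref{frozen} is equivalent to
\begin{equation}\label{kel}
(\mathsf H_0-\omega_*D\mathcal K)\xi=\tau'\xi,\qquad\mathsf H_0:=\Omega_*D-\frac{\omega_*}2\operatorname{sgn}D,
\end{equation}
where $\mathcal K$ has the kernel
\[
-\frac1{2\pi}\log\frac{|\zz(\beta)-\zz(\beta')||\zz(\beta)-\overline{\zz(\beta')}|}{|e^{\ii\beta}-e^{\ii\beta'}|}-\mathsf Q_\tau(e_{\zz(\beta')},e_{\zz(\beta)}).
\]
For large $n$ we have $\mathbb D\subset\Sigma$. On $\mathscr S_n$, this uses $\Omega_*=(1+O(\delta_0))\Gamma/(2\pi\eps^2)$. By Proposition~\ref{resp}, the mixed second derivative of the kernel is uniformly bounded. Hence $D\mathcal KD$ is uniformly bounded on $L^2_0$.

Since $|l||l-n|\ge n/2$ for $l\ne0,n$, it follows that
\[
\|\omega_*D\mathcal K(\mathsf H_0-\tau')^{-1}\|\le\frac{C\Omega_*}{n|\tau'-\tau_n^0|},\qquad\tau'\in\mathbb D\setminus\{\tau_n^0\}.
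\]
The Riesz projections of $\mathsf H_0$ and $\mathsf H_0-\omega_*D\mathcal K$ for $\partial\mathbb D$ therefore differ by $O(1/n)$. So \eqref{kel} has exactly one eigenvalue in $\mathbb D$. It is simple, it lies within $C\Omega_*/n$ of $\tau_n^0$, and it has an eigenvector $\xi=e^{\ii n\beta}+O_{L^2}(1/n)$.

Finally, $\langle\mathsf Th,h\rangle$ does not depend on the parametrization of the boundary. It is a positive multiple of $\sum_l|\xi_l|^2/l=1/n+O(1/n^2)$, which is positive.
\end{proof}

We denote the frequency given by Lemma~\ref{small} or Lemma~\ref{high} by $\tau_n$. By uniqueness of analytic continuation, it depends only on the wave, and not on the family, the units or the deformation. For a patch, with $n\ge n_0$ fixed and $\eps$ small, the uniqueness in Lemma~\ref{fix} shows that the two definitions agree.

\subsection{Radiation by a deep vortex}
It remains to find waves for which the right side of \eqref{im} is positive.

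\begin{proposition}\label{fgr}
Fix $n$ and $(\zeta_0,h_0)$ as in Lemma~\ref{small}. There are polynomials $\pi_+$ and $\pi_-$, with $\pi_-$ of degree exactly $n$, such that the following holds. Consider slow waves in scaled units, with $W\to0$ and $\Gamma\zeta_0/\eps^2\to\sqrt k$ for some $k>1$. Then
\begin{equation}\label{golden}
\frac{\Im\tau_n}{\Re\tau_n}=\eps^{2n}\left(\frac{(|\pi_+(k)|^2+|\pi_-(k)|^2)e^{-2k}}{2\zeta_0\langle\mathsf Th_0,h_0\rangle}+o(1)\right).
\end{equation}
For the patch with $n=2$, we have $\pi_+=0$ and $|\pi_-(k)|=2\pi k^2$.
\end{proposition}

\begin{proof}
Since $\Gamma=4\pi W\to0$, we have $(Y,a,\eps)\to(0,1,0)$. The vector $\mathcal E\widetilde h\in\mathfrak A$ depends only on $(Y,a,\eps)$, and it is analytic in these variables for small complex $\eps$. By \eqref{rot} and the normalization,
\[
\widetilde h_{\eps e^{\ii\beta}}(X)=e^{-\ii n\beta}\widetilde h_\eps(e^{\ii\beta}X).
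\]
So replacing $\eps$ by $\eps e^{\ii\beta}$ multiplies $\mathcal E\widetilde h$ by $e^{-\ii n\beta}$. Its Taylor series therefore contains only the monomials $\overline\eps^{\,n}|\eps|^{2l}$. Let $E$ be the coefficient of $\overline\eps^{\,n}$ at $(Y,a)=(0,1)$. For $\eps>0$, estimate \eqref{comp} gives
\begin{equation}\label{lead}
\mathcal Eh=\eps^n(E+o(1))\quad\text{in }\mathfrak A.
\end{equation}

We have $\widehat{e_z}(k)=-\ii\operatorname{sgn}(k)e^{|k|\Im z-\ii k\Re z}$. At $(Y,a)=(0,1)$, for real $\eps$ and $k>0$, this yields
\[
\widehat{\mathcal E\widetilde h}(k)=-\ii e^{-k}\int e^{-\ii k\eps\chi}\,\widetilde h\,d\nu,\qquad\widehat{\mathcal E\widetilde h}(-k)=\ii e^{-k}\int e^{\ii k\eps\overline\chi}\,\widetilde h\,d\nu.
\]
Neither $\chi$ nor $\widetilde h$ depends on $k$. Taking the coefficient of $\eps^n$ gives $\widehat E(\pm k)=\pi_\pm(k)e^{-k}$, with polynomials of degree at most $n$. The coefficient of $k^n$ in $\pi_-$ is
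\[
\frac{\ii^{n+1}}{n!}\int\overline X^nh_0\,d\nu,
\]
and this is nonzero because $\overline X^nh_0>0$.

For real $\tau$, the Plemelj formula applied to \eqref{flat} gives
\[
\Im\mathsf Q_\tau^\flat(E,\overline E)=\frac{1+\sigma k_\tau^2}{2(1+3\sigma k_\tau^2)}\bigl(|\widehat E(k_\tau)|^2+|\widehat E(-k_\tau)|^2\bigr),\qquad k_\tau(1+\sigma k_\tau^2)=\tau^2.
\]
In our limit, $\sigma\to0$, $\mathfrak w\to0$ and $k_{\Re\tau_n}\to k$. Now \eqref{im}, \eqref{lead} and Proposition~\ref{resp}(ii) give \eqref{golden}.

For the last assertion take $Y=0$. Lemma~\ref{reg} gives $\chi=X+O(\eps^2)$ and $j=1+O(\eps^2)$. The first-order term of $\log|\zz(X)-\overline{\zz(X')}|$ is a function of $X$ plus a function of $X'$, and it does not act on $\mathscr H$. Thus $\mathsf M=\mathsf M_0+O(\eps^2)$ and $\widetilde h=h_0+O(\eps^2)$. For $n=2$, only the terms in $k^2$ remain in $\pi_\pm$. For the patch, $\int X^2h_0\,d\nu=0$ and $\int\overline X^2h_0\,d\nu=4\pi$.
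\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Lemma~\ref{slow} provides $\mathscr S$. For $n\ge n_0$, Lemmas~\ref{fix} and~\ref{high} show that $\Im\tau_n$ is a nonnegative analytic function on the connected set $\mathscr S_n$. Apply Proposition~\ref{fgr} with a large $k$ that is not a root of $\pi_-$. The waves considered there eventually lie in $\mathscr S_n$, and they have $\Im\tau_n>0$. Hence
\[
\mathscr N:=\bigcup_{n\ge n_0}\{\pp\in\mathscr S_n:\Im\tau_n(\pp)=0\}
\]
has measure zero. Every wave of $\mathscr S\setminus\mathscr N$ has $\Im\tau_n>0$ for all large $n$.

Let $\mathscr M$ contain such a wave $\pp_0$. Let $\mathscr M'$ be any connected, open, relatively compact subset of $\mathscr M$ containing $\pp_0$. For all large $n$, the function $\Im\tau_n$ is analytic and nonnegative on $\mathscr M'$, and it is positive at $\pp_0$. So $\tau_n$ is an unstable frequency outside the zero set of a nonzero analytic function. Countably many sets $\mathscr M'$ cover $\mathscr M$. Using one $n$ on each gives (i), and using all large $n$ gives (ii).

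For (iii), apply \eqref{golden} with $n=2$, $\zeta_0=1/(2\pi)$ and $\langle\mathsf Th_0,h_0\rangle=4\pi^2$. In scaled units it gives $\Im\tau_2/\Re\tau_2\sim\pi(k\eps)^4e^{-2k}$, which is \eqref{rate}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Part (i) is Lemma~\ref{cores}. For (ii), we use the surface $\mathscr M_{\rm reg}$. Near each point of $\mathscr C_{\rm reg}$, the disk in Lemma~\ref{small} lies in $\Sigma$ when $d_0$ and $\eps$ are small. These disks are concentric, so the local definitions of $\tau_2$ agree. After thinning the collar, $\Im\tau_2$ is a nonnegative analytic function on $\mathscr M_{\rm reg}$.

For small $\delta_0$, it is also analytic on the connected set of slow waves with $\Gamma\zeta_0>2\eps^2$ in scaled units. By Proposition~\ref{fgr}, it does not vanish identically on that set, and hence it does not vanish on any open part of it. That set meets $\mathscr M_{\rm reg}$ in a nonempty open set. Thus $\Im\tau_2\not\equiv0$ on $\mathscr M_{\rm reg}$, and every wave outside its zero set is spectrally unstable.
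\end{proof}

\section{Nonlinear instability}\label{S6}

We follow the strategy of Friedlander, Strauss and Vishik \cite{FSV}. If the wave were stable in a high norm, interpolation would control the derivatives lost in the nonlinear terms.

\subsection{Coordinates and the linear group}
Fix a patch wave. Its patch boundary is smooth by the proof of Lemma~\ref{high}. Equation \eqref{bern} can be solved for $Y''$ with a gain of one derivative, as in \cite[Lemma~4.2]{DZ2}, so $Y\in H^l$ for every $l$.

Choose smooth coordinates $(\beta,I)$ near the patch boundary, with $dp=d\beta\,dI$. We take $I=0$ on the boundary and $I>0$ outside, with $\beta$ as in Lemma~\ref{high}. A nearby patch of the same area is bounded by a curve $I=\xi(\beta)$, where $\xi$ has zero mean. Let $\mathsf u:=v\cdot(1,\eta')$ on the surface, and let $\eta_*$ and $\mathsf u_*$ be the steady values. The coordinates of a nearby flow are
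\[
\mathbf u=(\eta-\eta_*,\phi,\xi),\qquad\phi'=\mathsf u-\mathsf u_*.
\]
With $\Psi$ now the stream function of the unsteady flow, \eqref{euler} becomes
\begin{equation}\label{evol}
\begin{gathered}
\eta_t=v\cdot(-\eta',1),\qquad\phi_t=\frac{W^2-|v|^2}2+v_2\eta_t-g\eta-\sigma\kappa,\\
\xi_t=\partial_\beta\bigl[\Psi(\beta,\xi(\beta))\bigr].
\end{gathered}
\end{equation}
Solutions are understood to be continuous in time in these coordinates. In this section $\|\cdot\|_k$ is the norm of $\mathbb X^k$.

\begin{lemma}\label{semi}
For every integer $k\ge2$, system \eqref{evol} has the form $\mathbf u_t=\mathcal L\mathbf u+\mathcal N(\mathbf u)$, with
\[
\|\mathcal N(\mathbf u)\|_k\le C\|\mathbf u\|_{k+3}^2\qquad\text{for small }\|\mathbf u\|_{k+3}.
\]
The operator $\mathcal L$ generates a strongly continuous group on $\mathbb X^0$, and its eigenfunctions belong to every $\mathbb X^k$.
\end{lemma}

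\begin{proof}
The velocity is the sum of $We_1$, the Biot--Savart field of the patch, and a decaying irrotational field with prescribed tangential component on the surface. The Biot--Savart field is a contour integral with a logarithmic kernel, and its traces on the two boundaries depend smoothly on $(\eta,\xi)$ in these spaces.

The map from the tangential to the normal component of the irrotational field is bounded on $L^2$ and analytic in $\eta'\in L^\infty$; see \cite{CM} and \cite[Chapter~3]{La}. Translation invariance and the Leibniz rule give the same property on $H^l$ for $\eta'\in W^{l,\infty}$. Cauchy's formula gives the interior values of this field. So the right side of \eqref{evol} is a $C^2$ map from a ball of $\mathbb X^{k+3}$ into $\mathbb X^k$, and Taylor's formula gives the estimate.

Put $\Xi:=\Re Z|_\R$. The substitution
\[
N=\Xi'\,(\eta-\eta_*)\circ\Xi,\qquad\varphi=\bigl(\phi-v_2(\eta-\eta_*)\bigr)\circ\Xi,\qquad h\,d\nu=\omega_*\xi\,d\beta,
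\]
with the steady $v_2$, is an isomorphism of each $\mathbb X^k$. It turns $\mathbf u_t=\mathcal L\mathbf u$ into \eqref{lins}--\eqref{linc}.

For large $C$, the operator $\widetilde{\mathsf L}:=\mathsf L+\operatorname{diag}(C,\langle D\rangle-|D|)$ defines an equivalent inner product on $H^1\times H^{1/2}$. In this inner product, $\mathsf S\widetilde{\mathsf L}$ is self-adjoint, since it is the inverse of the bounded, injective, symmetric operator $\widetilde{\mathsf L}^{-1}\mathsf S$. By the form of the kernel in \eqref{kel}, the operator $\mathcal L$ is a bounded perturbation of the skew-adjoint operator
\[
\operatorname{diag}(-\ii\mathsf S\widetilde{\mathsf L},-\Omega_*\partial_\beta).
\]
So it generates a group. Both diagonal blocks are elliptic and the perturbation is bounded on every $\mathbb X^k$. Hence eigenfunctions are smooth.
\end{proof}

\subsection{Escape from the orbit}
Let $\mathbf u_b$ be the coordinates of the wave translated by a small distance $b$. Its potential component is $-\int_0^b(\mathsf u_*-W)(\cdot-b')\,db'$, so $b\mapsto\mathbf u_b$ is smooth in every $\mathbb X^k$. Put $\mathbf e:=\partial_b\mathbf u_b|_{b=0}\ne0$. Then $\mathcal L\mathbf e=0$.

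Write $\mathbf u=l(\mathbf u)\mathbf e+\mathsf P\mathbf u$ for the $L^2$-orthogonal decomposition. Since $\mathbf e$ is smooth, $l\circ\mathcal L$ is bounded on $\mathbb X^0$. Also $\|\mathsf P\mathbf u_b\|_0=O(b^2)$.

\begin{proof}[Proof of Theorem~\ref{T3}]
Set
\[
\gamma_k:=\limsup_{t\to\infty}\frac1t\log\|e^{t\mathcal L}\|_{\mathbb X^k\to\mathbb X^0}.
\]
These numbers are finite and nonincreasing in $k$. Their limit $\gamma_\infty$ is positive, because there is a smooth growing mode. Put $\gamma:=\frac34\gamma_\infty$. Choose $k\ge2$ with $\gamma_k<\frac32\gamma$, and let $s\ge4(k+3)$.

Since $\gamma_s>\gamma$, the uniform boundedness principle gives a real $\mathbf y(0)\in\mathbb X^s$ such that $\mathbf y(t):=e^{t\mathcal L}\mathbf y(0)$ has $e^{-\gamma t}\|\mathbf y(t)\|_0$ unbounded. We have
\begin{equation}\label{along}
\Bigl|\frac d{dt}l(\mathbf y)\Bigr|=|l(\mathcal L\mathsf P\mathbf y)|\le C\|\mathsf P\mathbf y\|_0,
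\end{equation}
so $e^{-\gamma t}\|\mathsf P\mathbf y(t)\|_0$ is also unbounded. Choose $T_i\to\infty$ at which this function is at least one and equals its maximum over $[0,T_i]$.

For a small constant $\epsilon>0$, put $\mathbf y_i:=\epsilon\mathbf y/\|\mathsf P\mathbf y(T_i)\|_0$. By \eqref{along},
\begin{equation}\label{lin}
\|\mathsf P\mathbf y_i(T_i)\|_0=\epsilon,\qquad\|\mathbf y_i(t)\|_0\le C_0\epsilon e^{-\gamma(T_i-t)}\quad(0\le t\le T_i).
\end{equation}
Moreover, $\|\mathbf y_i(0)\|_s\le C\epsilon e^{-\gamma T_i}\to0$. All constants below are independent of $i$ and $\epsilon$.

Let $\delta:=\epsilon^2$, and suppose that a solution $\mathbf u$ with datum $\mathbf y_i(0)$ remains $\delta$-close to the orbit on $[0,T_i]$. Consider the largest initial interval on which
\begin{equation}\label{boot}
\|\mathbf u(t)\|_0\le2C_0\epsilon e^{-\gamma(T_i-t)}.
\end{equation}
On this interval the centroid of the patch has moved by $O(\epsilon)$. So the translation $b$ in the definition of $\delta$-closeness is $O(\epsilon)$. Undoing it gives $\|\mathbf u\|_s\le C$ and $\|\mathbf u-\mathbf u_b\|_0\le C\delta$. In particular,
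\begin{equation}\label{close}
\|\mathsf P\mathbf u(t)\|_0\le C\epsilon^2.
\end{equation}

By interpolation and Lemma~\ref{semi}, $\|\mathcal N(\mathbf u)\|_k\le C\|\mathbf u\|_0^{3/2}$. Since $\gamma_k<\frac32\gamma$, Duhamel's formula yields
\[
\|\mathbf u(t)-\mathbf y_i(t)\|_0\le C\epsilon^{3/2}e^{-\frac32\gamma(T_i-t)}.
\]
For small $\epsilon$ this strictly improves \eqref{boot}, which therefore holds up to $T_i$. Then \eqref{lin} gives $\|\mathsf P\mathbf u(T_i)\|_0\ge\epsilon-C\epsilon^{3/2}$. For small $\epsilon$, this contradicts \eqref{close}.
\end{proof}

\end{document}
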